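# Fully Dynamic Max Flow with Multiple Sources and Sinks in Planar Digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $G$ be a planar $n$-vertex digraph with integer capacities up to $C$, in which any vertex may be a source or a sink of bounded capacity. We study the problem of maintaining the exact max flow value while arcs are inserted and deleted and capacities, sources and sinks change. We give a deterministic data structure with $n^{2/3+o(1)}\log^{O(1)}C$ worst-case time per operation. To our knowledge, no sublinear bound was known for this problem, even with one source and one sink.

In particular, we obtain an exact fully dynamic max $st$-flow oracle for arbitrary query pairs. The best earlier oracle for planar digraphs is $(1-\varepsilon)$-approximate and takes about $n^{6/7}$ time per operation.

The main tool is a sparsifier for residual networks. Suppose that the $k$ terminals of a planar network lie on at most two faces. After almost-linear preprocessing, given only the amounts that some flow sends through the terminals, we build in $\tilde O(k)$ time a digraph that preserves all residual terminal cuts up to a polylogarithmic factor.

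# 1 Introduction

Max flow in planar digraphs is well understood in the static setting. It takes $O(n\log n)$ time for one source and one sink [2], and $O(n\log^3 n)$ time for arbitrary sets of sources and sinks [3]. The second problem is the one that arises in image segmentation, where every pixel is a source or a sink. In video applications it is solved many times with small changes in between, and Kohli and Torr [19] introduced *dynamic graph cuts* for this purpose. Their method reuses the previous flow, but it has no sublinear worst-case bound.

Sublinear bounds are known for a single source/sink pair. For *undirected* plane graphs, Italiano et al. [11] support updates and exact max $st$-flow queries in $\tilde O(n^{2/3})$ time. Filtser et al. [8] recently obtained $n^{o(1)}$ time for $(1+\varepsilon)$-approximate answers. For planar *digraphs*, the known dynamic structures are approximate. Karczmarz maintains a $(1-\varepsilon)$-approximation for one fixed pair in $\tilde O(n^{2/3}/\varepsilon)$ amortized time [14]. For arbitrary pairs he gives a $(1-\varepsilon)$-approximate oracle with $\tilde O(n^{6/7}/\varepsilon)$ time per capacity change or query [15]. His exact oracle [15] is static. All of these results reduce to shortest paths or cycles in the dual graph, and that reduction does not cover many sources and sinks of bounded capacity.

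We solve the exact directed problem with any number of sources and sinks. Our structure is deterministic and takes $n^{2/3+o(1)}\log^{O(1)}C$ worst-case time per operation. The graph must stay planar, but its embedding may change. By the usual reductions to min cut, the same bound holds for the minimum weight of a vertex cover in a planar bipartite graph, and for the minimum of a binary submodular pairwise energy on a planar graph. The exponent $2/3$ is also the best published one for exact dynamic distances in planar graphs [7]. Even for dynamic planar reachability, which is a special case of our problem, it stood from 1993 [24] until the recent randomized $O(n^{0.664})$ bound of Karczmarz and Włodarczyk [16].

Our starting point is the single-source all-sinks algorithm of Łącki, Nussbaum, Sankowski and Wulff-Nilsen [20], which builds on the flow partition scheme of [12, 3]. They push flow to the boundary of a piece once and reuse it for many later computations. From then on the flow is kept *implicitly*, by boundary excesses and dual distances. They also observe that the effect of pushing flow on a dual path depends only on the ends of the path and on how it winds around a hole. We use all of these ideas. What we cannot use is their flow fixing procedure, which balances the excesses on a boundary. Its running time is quadratic in the size of the boundary, which means linear time on a separator of size $\sqrt n$.

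We instead replace each implicitly represented residual piece by a sparse non-planar digraph, run a general max flow algorithm on the union, and repeat. An iteration of this kind was used for decomposable submodular minimization by Axiotis et al. [1], with graphs of size $O(k^2)$ and quality $O(k^2)$ for a component with $k$ terminals. Our main contribution is a construction of size $\tilde O(k)$ and polylogarithmic quality that does not read the piece. Sparsifiers of near-linear size were known for undirected planar cuts [6, 8] and for planar reachability [24]. Exact cut sparsifiers need size $\Omega(k^2)$ already for grids [10].

Section 2 contains definitions and the tools that we use. Section 3 presents the data structure, assuming the sparsifier. In Section 4 we construct the sparsifier for pieces with one hole. In Section 5 we extend it to two holes and obtain the main theorem. We close with open questions in Section 6.

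# 2 Preliminaries

The input is a simple planar digraph $G$ on a fixed set of $n$ vertices. Every arc has an integer capacity in $[0,C]$. Every vertex $v$ has an integer *supply* $a(v)$ and *demand* $b(v)$ in $[0,C]$. Add a source $s$, a sink $t$, and arcs $(s,v)$ and $(v,t)$ of capacities $a(v)$ and $b(v)$. The resulting max $st$-flow value is denoted $\mathrm{val}(G)$. An *update* inserts or deletes an arc, or changes one capacity, supply or demand.

The notation $\tilde O$ hides factors polynomial in $\log(nC)$, and $O^*$ also hides $n^{o(1)}$. All capacities below are at most $(nC)^{O(1)}$. With such capacities and costs, a min-cost circulation in an $m$-arc graph, and hence a max flow, can be found deterministically in $O^*(m)$ time [4]. The same bound holds for shortest paths with negative lengths, by the reduction in [5], and therefore for optimal dual potentials.

## 2.1 Flows

A *network* $N$ is a connected graph with a set $T$ of *terminals*. Each edge is a pair of opposite arcs with non-negative integer capacities. For a vertex set $S$, let $c(S)$ be the capacity of the arcs leaving $S$, let $\bar S$ be its complement, and let $\chi_S$ be its indicator function. We call $S\cap T$ the *trace* of $S$. The function $c$ is submodular.

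A *flow* respects the capacities and is conserved outside $T$. Its *boundary vector* $x$ gives the net outflow at each terminal, and vectors of this kind are called *feasible*. By the max-flow min-cut theorem, $x$ is feasible if and only if $x(T)=0$ and $x(S\cap T)\le c(S)$ for all $S$. Under any flow with boundary vector $x$, the residual capacity of $S$ is
$$c_x(S)=c(S)-x(S\cap T).$$
So for disjoint $A,B\subseteq T$, the max residual flow value from $A$ to $B$,
$$g(A,B)=\min\{c_x(S): A\subseteq S,\ S\cap B=\emptyset\},$$
depends only on $x$. If $A\subseteq A'$ and $B\subseteq B'$, then
$$g(A',B')-g(A,B')\ \ge\ g(A',B)-g(A,B). \tag{1}$$
To see this, take optimal sets for $(A',B')$ and $(A,B)$. Their intersection is a candidate for $(A,B')$ and their union is a candidate for $(A',B)$, so (1) follows from submodularity.

A capacitated digraph $H$ whose vertex set contains $T$ is an *$\alpha$-sparsifier* of $(N,x)$ if:

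- **(H1)** for every $Y\subseteq T$, $H$ can send $g(Y,T\setminus Y)$ units from $Y$ to $T\setminus Y$;
- **(H2)** if $y$ is the boundary vector of a flow in $H$, then $x+y/\alpha$ is feasible in $N$.

## 2.2 Pieces with Two Holes

An *$r$-division with few holes* of a triangulated plane graph partitions its edges into $O(n/r)$ connected regions of size $O(r)$. Each region shares $O(\sqrt r)$ *boundary vertices* with other regions, and these lie on $O(1)$ faces of the region. Such a division can be found in linear time [18]. We need to reduce the number of these faces to two, which we do by breadth-first slicing in the manner of Lipton and Tarjan [21].

**Lemma 1.** *Let $K$ be a connected plane graph with $m$ vertices and $\eta\ge1$ marked faces. In $\tilde O(m)$ time we can find a set $X$ of $O(\eta\sqrt m)$ vertices such that, for every component $K'$ of $K-X$, the set $X$ and the marked faces together lie in at most two faces of $K'$.*

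*Proof.* Choose a *representative* vertex on each marked face, and run breadth-first search from one of them, the root. Let $\beta=\lceil\sqrt m\rceil$. Select every $\beta$-th level, starting from a level in $[1,\beta]$ chosen so that the selected levels contain at most $m/\beta$ vertices.

A *zone* is either $K$ itself or, for a selected level $\ell$, a component of the subgraph induced by the levels $\ge\ell$ that contains a representative. Zones form a tree under inclusion, which can be computed by union-find. The *rim* of a zone is its first level, and its *body* is the zone minus its children. A zone is *special* if it has at least two children or if its body contains a representative. Every leaf zone is special, so every other non-special zone has exactly one child.

Put all rims into $X$. For each special zone, also add the search paths that lead to its rim from each representative in its body and from one rim vertex of each child. There are $O(\eta)$ such paths, each with at most $\beta$ edges. All representatives are now in $X$, so each marked face lies in the same face of $K'$ as its representative.

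The component $K'$ lies in the body of one zone. The rim of this zone and the vertices outside the zone induce a connected graph, since their search paths to the root stay in this set. Each child zone is connected as well. If the zone is not special, these two connected sets cover $X$ and avoid $K'$. If it is special, the added paths join all of these sets into one connected set that covers $X$ and avoids $K'$. □

## 2.3 Cuts and Dual Distances

We draw a network in a disk or an annulus, with its terminals on the boundary circles. The circles, and also their terminal sets, are called *holes*. A *gap* is the part of a circle between consecutive terminals. An *interval* is a cyclically consecutive set of terminals of one hole. It is *proper* if it is neither empty nor the whole hole.

The *dual* has one vertex for each region of the drawing, and hence one for each gap. We identify each arc with its dual arc, whose length is the capacity. For an integer function $h$ on the vertices, let $\nabla h(u,v)=h(u)-h(v)$. By planar duality, the functions $\nabla h$ are exactly the integer circulations in the dual after the gaps of each hole are merged. Without merging, the integer circulations are those $\nabla h$ with $h$ constant on each hole.

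**Lemma 2.** *Let $N$ be drawn in a disk.*

(a) *For a proper interval $Z$, the least capacity of a set with trace $Z$ is attained by a set whose leaving arcs form a simple dual path between the end gaps of $Z$. After $\tilde O(|N|)$ preprocessing, this capacity can be reported in $\tilde O(1)$ time.*

(b) *For disjoint non-empty intervals $U$ and $V$, the minimum defining $g(U,V)$ is attained by a set whose trace is an interval.*

*Proof.* Part (a) is the duality of Hassin [9]. If $S$ has trace $Z$, then $\nabla\chi_S$ is a unit dual flow between the two gaps and so contains a path. Conversely, every simple path between these gaps bounds a set with trace $Z$. All gaps lie on one face of the dual, so Klein's multiple-source shortest path structure [17] reports the distances in $O(\log|N|)$ time after $O(|N|\log|N|)$ preprocessing.

For (b), work in the residual network. Join consecutive terminals of $U$ by edges of infinite capacity along the boundary, and do the same for $V$. Given a min cut, keep only the component that contains $U$, and then add all components of the complement that miss $V$. The capacity does not increase and both sides become connected. By planarity the trace is an interval. □

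For a hole with $k$ terminals, number the gaps twice around the circle and write a proper interval as a pair $(i,j)$ with $0<j-i<k$. Let $d(i,j)$ be the least value of $c_x(S)$ over sets $S$ that meet the hole in this interval. We may also require that $S$ contain, or avoid, all terminals of another hole. Submodularity gives
$$d(i,j)+d(i',j')\ge d(i,j')+d(i',j)$$
for $i<i'$ and $j<j'$, whenever the four entries are defined. So $-d$ is a partial Monge matrix. Given $\tilde O(1)$-time access to its entries, the structure of Kaplan et al. [13] is built in $\tilde O(k)$ time and finds the minimum of $d$ over any contiguous submatrix in $\tilde O(1)$ time. We call this a *range minimum*. By Lemma 2(b), in a disk every $g(U,V)$ is a range minimum.

# 3 Dynamic Max Flow

In this section we assume the following statement, which is proved as Theorem 1 in Section 5. Let $N$ be a plane network with $m$ edges and positive capacities, whose $k$ terminals are leaves lying on at most two faces. After $O^*(m)$ preprocessing, an $\alpha$-sparsifier of $(N,x)$ with $\alpha=\tilde O(1)$ can be built in $\tilde O(k)$ time for any feasible integer $x$.

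## 3.1 Maintaining the Pieces

Fix $r\in[1,n]$. As is usual for dynamic planar graphs [24], we work in *phases* of $\lceil n/r\rceil$ updates. At the start of a phase we embed $G$. We replace each vertex of degree more than three by a path whose arcs have capacity $nC+1$, and let one vertex of the path represent it. No min cut splits such a path. Call the resulting plane graph $G_0$.

During the phase we maintain a vertex set $W$ with the following invariant: every component $K$ of $G_0-W$ has $O(r)$ vertices, and its neighbors in $W$ lie in at most two faces of $K$.

To initialize $W$, triangulate $G_0$ and compute an $r$-division with few holes. Apply Lemma 1 to each region, marking the faces that contain its boundary vertices. Let $W$ consist of all boundary vertices and all the sets $X$. A component $K$ of $G_0-W$ is a subgraph of one of the components $K'$ from the lemma, and each face of $K'$ lies in a face of $K$. So the invariant holds, and $|W|=O(n/\sqrt r)$.

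The *piece* of a component $K$ consists of $K$ and the edges from $K$ to $W$. Each of these edges ends in a private copy of its endpoint in $W$, and the copies are the terminals. Thus the terminals are leaves and lie on at most two faces. Arcs between vertices of $W\cup\{s,t\}$ are called *explicit*.

To perform an update, we call the following procedure on the one or two vertices involved. The affected arc is then explicit, so we can simply edit, insert or delete it.

Algorithm MOVETOBOUNDARY($v$):

1. If $v\in W$, stop. Otherwise let $K$ be the component containing $v$, and add $v$ to $W$.
2. In each of the at most three components of $K-v$, mark the at most three faces that contain $v$ or a former neighbor of $K$ in $W$. Apply Lemma 1 and add the resulting set to $W$.
3. Preprocess the new pieces as in Section 3.2.

A call preserves the invariant, adds $O(\sqrt r)$ vertices to $W$, and creates pieces of total size $O(r)$. So throughout the phase there are $O(n/\sqrt r)$ terminals and explicit arcs.

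## 3.2 Pushing Flow to the Boundary

The next lemma removes the supplies and demands from a piece. Terminals have no supply or demand within a piece.

**Lemma 3.** *For a piece $N$ we can compute in $O^*(|N|)$ time capacities $c'\ge0$, an integer vector $z$ on $T$ and an integer $\kappa$ such that, for all $Y\subseteq T$,*
$$\min_{S\cap T=Y}\big(c(S)+a(\bar S)+b(S)\big)=\kappa+z(Y)+\min_{S\cap T=Y}c'(S).$$

*Proof.* Add $s$, $t$ and their arcs to $N$. Push a max flow from $s$ to $T\cup\{t\}$, and then a max residual flow from $T\cup\{s\}$ to $t$. Let $c'$ be the final residual capacities, and let $\kappa$ and $z(u)$ be the net outflows at $s$ and at $u\in T$. The expression minimized on the left equals $\kappa+z(Y)$ plus the residual capacity of $S\cup\{s\}$. This residual capacity is at least $c'(S)$.

Let $A$ be the set reachable from $s$ after the first push. No residual arc leaves $A$, so the second flow does not enter $A$, and this stays true. Let $B$ be the set of vertices that can reach $t$ at the end. The sets $A$, $B$ and $T$ are pairwise disjoint. The set $(S\cup A)\setminus B$ contains $s$ and has trace $Y$. Every residual arc leaving it is an arc of $N$ that leaves $S$. Hence its residual capacity is at most $c'(S)$. □

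We represent the term $z(Y)$ by explicit arcs. If $z(u)>0$, we add an arc $(u,t)$ of capacity $z(u)$. If $z(u)<0$, we add an arc $(s,u)$ of capacity $-z(u)$ and add $z(u)$ to $\kappa$. Let $\kappa^*$ be the sum of the constants over all pieces.

To make capacities positive, let $Q$ be a sufficiently large polynomial in $nC$. We multiply all explicit capacities by $Q$ and give the arcs of each piece the capacities $Qc'+1$. Each piece is then preprocessed for Theorem 1. Let $\Gamma$ be the union of the explicit arcs and the pieces, with each terminal identified with its vertex in $W$. By Lemma 3, the min $st$-cut value of $\Gamma$ is
$$Q\,(\mathrm{val}(G)-\kappa^*)+e,\qquad 0\le e=O(n). \tag{2}$$

## 3.3 Answering a Query

We compute a flow in $\Gamma$ without looking inside the pieces. The flow is stored on the explicit arcs. For each piece $N$ we store only a feasible integer boundary vector $x_N$. Let $F_0=(nC)^{O(1)}$ bound the total capacity of $\Gamma$. We take $\alpha$ to be an integer.

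Algorithm MAXFLOWVALUE:

1. Start with the zero flow, and repeat steps 2–4 for $\lceil\alpha\ln F_0\rceil$ rounds.
2. Let $H$ be the union of the residual explicit arcs and an $\alpha$-sparsifier of $(N,x_N)$ for each piece $N$.
3. Divide all capacities of $H$ by $\alpha$, round them down, and compute an integer max $st$-flow.
4. Add this flow on the explicit arcs. Add its boundary vector in each sparsifier to the corresponding $x_N$.
5. After the last round, divide the total flow value by $Q$, round to the nearest integer, add $\kappa^*$, and return the result.

**Lemma 4.** *Algorithm* MAXFLOWVALUE *returns $\mathrm{val}(G)$ in $O^*(n/\sqrt r)$ time.*

*Proof.* By (H2) the vectors $x_N$ stay feasible, so we always represent an $st$-flow in $\Gamma$. Let $F$ be the max residual flow value in $\Gamma$ at the start of a round, and let $m_H=\tilde O(n/\sqrt r)$ bound the number of arcs of $H$. By (H1), every $st$-cut of $H$ has capacity at least $F$. So step 3 finds at least $F/\alpha-m_H$ units, and $F-\alpha m_H$ is multiplied by at most $1-1/\alpha$.

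At the end, $F\le\alpha m_H+1=\tilde O(n)$. Both this error and the error in (2) are below $Q/2$, so step 5 is correct. There are $\tilde O(1)$ rounds, and each takes $O^*(m_H)$ time. □

# 4 Sparsifying a Piece with One Hole

We first solve a covering problem on a grid, whose cell $(i,j)$ stands for the flow from the $i$-th terminal of one list to the $j$-th terminal of another. We then turn the cover into a digraph. The *dyadic intervals* of a list are the nodes of a balanced binary tree over it. All lists have length $O(k)$, where $k\ge2$. We write $\Lambda=O(\log nC)$ for the number of bits in a cut value.

## 4.1 Covering by Hubs

Let $D$ and $E$ be non-negative integer functions on the cells of $[p]\times[q]$. Let $\gamma$ be a non-negative function on rectangles that is monotone under inclusion. Assume that for all $i\le i'$ and $j\le j'$:

- **(S1)** $D(i,j')\le D(i,j)\le D(i',j)$, and $D(i',j)-D(i,j)\ge D(i',j')-D(i,j')$;
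- **(S2)** $D(i',j)\le D(i,j)+D(i',j')+\gamma([i,i']\times[j,j'])$.

Assume that $E$ satisfies the same conditions when the order of both coordinates is reversed.

A *traffic* is a non-negative function $M$ on cells. It is *admissible* if, for every $(i,j)$,
$$M([1,i]\times[j,q])\le D(i,j)\quad\text{and}\quad M([i,p]\times[1,j])\le E(i,j).$$
A *hub* is a rectangle with a *weight*, which is a power of two. The staircases in the next proof are analogous to shallow cuttings in range searching [22].

**Lemma 5.** *In $\tilde O(p+q)$ time, and with as many evaluations of $D$ and $E$, we can find a family of hubs with $O(\Lambda)$ different weights such that:*

(a) *every admissible traffic vanishes outside the hubs, and has mass at most $4\theta$ on each hub of weight $\theta$;*

(b) *$\min(D,E)\ge\theta$ on every cell of a hub of weight $\theta$;*

(c) *every rectangle $\rho$ meets $O(\log k)\cdot(1+\gamma(\rho)/\theta)$ hubs of weight $\theta$.*

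*Proof.* For each $\theta=\frac12,1,2,\dots$, up to the first value that exceeds all values of $D$ and $E$, we build a staircase. Put $i_0=0$. For $e=1,2,\dots$, let $u_e=i_{e-1}+1$, and stop if $u_e>p$ or $D(u_e,q)\ge\theta$. Otherwise use binary search to find

- the least $j_e$ with $D(u_e,j_e)<\theta$, and
- the largest $i_e$ with $D(i_e,j_e)<2\theta$.

Both sequences are strictly increasing. Let $\mathcal D_\theta=\bigcup_e[1,i_e]\times[j_e,q]$. By monotonicity,
$$\{D<\theta\}\subseteq\mathcal D_\theta\subseteq\{D<2\theta\}.$$
Define $\mathcal E_\theta$ symmetrically.

Say that step $e$ is *visible* in $\rho$ if $\rho$ contains cells $(i_e,j)\in\mathcal D_\theta$ and $(i_e+1,j)\notin\mathcal D_\theta$ for some $j$. Such a $j$ satisfies $j_e\le j<j_{e+1}$, where the last step has $j_{e+1}=q+1$. We claim that at most $3+\gamma(\rho)/\theta$ steps are visible.

Let the first and last visible steps be $a-1$ and $b$, and assume $a\le b$. Then $(u_a,j_a)$ and $(u_b,j_b)$ lie in $\rho$. For $a\le e<b$ we have $D(u_{e+1},j_e)-D(u_e,j_e)>\theta$. By (S1), the same holds with $j_a$ in place of $j_e$. Summing over $e$ and applying (S2), we get
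$$(b-a)\theta\le D(u_b,j_a)-D(u_a,j_a)\le D(u_b,j_b)+\gamma(\rho)<\theta+\gamma(\rho).$$
This proves the claim, and the same bound holds for $\mathcal E_\theta$.

For each $\theta$ except the last, consider the two *shapes*
$$\mathcal D_{2\theta}\setminus(\mathcal D_\theta\cup\mathcal E_\theta)\qquad\text{and}\qquad\mathcal E_{2\theta}\setminus(\mathcal D_\theta\cup\mathcal E_\theta).$$
We split each shape $\mathcal K$ into hubs of weight $\theta$. For a dyadic $U\subseteq[p]$, let $V(U)=\{j:U\times\{j\}\subseteq\mathcal K\}$. Every column of $\mathcal K$ is an interval, so the sets $V(U)$ are intervals and can be computed bottom-up. Let $U^+$ be the parent of $U$, with $V(U^+)=\emptyset$ when $U$ is the root. The set $U\times(V(U)\setminus V(U^+))$ consists of at most two rectangles, and we make them hubs. These $O(p)$ hubs cover $\mathcal K$.

Property (b) is immediate. An admissible traffic vanishes on $\mathcal D_{1/2}\cup\mathcal E_{1/2}$, where $D$ or $E$ is zero, and every other cell belongs to a shape. If a rectangle $U\times V$ lies in $\mathcal D_{2\theta}$, its mass is at most $D(\max U,\min V)<4\theta$. The case of $\mathcal E_{2\theta}$ is symmetric. This gives (a).

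For (c), let $\rho=U_0\times V_0$, and consider a hub $U\times V$ of the shape $\mathcal K$ that meets $\rho$. If $U$ is not the root and $U^+\not\subseteq U_0$, then $U^+$ contains an end of $U_0$. These cases and the root account for $O(\log k)$ hubs. Otherwise pick $j\in V\cap V_0$. In row $j$, the interval $U^+$ has cells both inside and outside $\mathcal K$. So one of the three staircases that define $\mathcal K$ has a visible step whose column lies in $U^+$. Each column lies in $O(\log k)$ dyadic intervals, and (c) follows from the claim. □

## 4.2 From Hubs to a Digraph

A *strip* consists of two lists $I$ and $J$ of terminals, functions $D,E,\gamma$ on $I\times J$ as above, and non-negative integer functions $A$ and $B$ on the intervals of $I$ and of $J$, respectively. Both $A$ and $B$ are monotone under inclusion. The *gadget* of a strip is the following acyclic digraph.

1. Every dyadic $U\subseteq I$ has a *gate*, which is an arc of capacity $A(U)$. Each terminal of $I$ leads to the gate of its singleton, and each gate leads to the gate of its parent.
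2. Every dyadic $V\subseteq J$ has a gate of capacity $B(V)$. Each gate leads to the gates of its children, and the gate of a singleton leads to its terminal.
3. Every hub $U\times V$ of weight $\theta$ is an arc of capacity $4\theta$. It is entered from the gates of the maximal dyadic subintervals of $U$, and it leads to the gates of the maximal dyadic subintervals of $V$.

All connecting arcs have infinite capacity. The gadget has $\tilde O(|I|+|J|)$ arcs. A path through it uses exactly one hub, and that hub contains the cell given by the ends of the path.

**Lemma 6.** (a) *The gadget can route every admissible traffic $M$ that satisfies $M(U\times J)\le A(U)$ and $M(I\times V)\le B(V)$ for all intervals $U$ and $V$.*

(b) *In any flow through the gadget, the paths from an interval $U$ to an interval $V$ that use one given hub carry $O(\log k)\cdot\min(A(U),B(V))$ units.*

(c) *Suppose that $\gamma(U\times V)=O(\mu)$ and that one of the following holds: $A(U)\le\mu$, or $B(V)\le\mu$, or $\min(D,E)\le\mu$ on all of $U\times V$. Then the paths from $U$ to $V$ carry $O(\mu\Lambda\log^2k)$ units in total.*

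*Proof.* For (a), send the traffic of each cell through one hub that contains it. The hubs are not overloaded, by Lemma 5(a). The gate of $U$ carries only traffic from $U$, and the gate of $V$ carries only traffic to $V$.

For (b), let the hub be $U'\times V'$. Each of the paths passes the gate of a maximal dyadic subinterval of $U\cap U'$. There are $O(\log k)$ such gates, each of capacity at most $A(U)$. The bound for $B(V)$ is symmetric.

For (c), fix a weight $\theta$. If $\theta\le\mu$, then by Lemma 5(c) the hubs of weight $\theta$ that meet $U\times V$ have total capacity $O(\mu\log k)$. If $\theta>\mu$, there are $O(\log k)$ such hubs. In the first two cases each carries $O(\mu\log k)$, by (b). In the third case there are none, by Lemma 5(b). Now sum over the weights. □

## 4.3 Flow Within a Hole

Let $N$ have positive capacities and one or two holes. Call a vertex set $S$ *critical* if $S$ and $\bar S$ are non-empty and connected, and $S$ has the least capacity among the sets with its trace. The arcs leaving a critical set form a simple cycle in the ordinary planar dual. This cycle visits each hole at most once, so $S$ meets each hole in an interval.

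**Lemma 7.** *If $y(T)=0$ and $y(S\cap T)\le\alpha c_x(S)$ for all critical $S$, then $x+y/\alpha$ is feasible.*

*Proof.* Otherwise, let $S$ be a set that violates the inequality and has the least capacity $c(S)$. Then $S$ has the least capacity among sets with its trace. Suppose that $S$ splits into two parts with no edge between them. Both sides of the inequality are additive over the parts, so one part violates it. That part has smaller capacity, since all capacities are positive. If $\bar S$ splits, the same argument applies to the complements of its two parts. So $S$ is critical, a contradiction. □

List the terminals of a hole in cyclic order. For each dyadic interval with two children, we create two strips: $I$ is one child and $J$ is the other. Both lists are ordered away from the gap that separates them. We set
$$D(i,j)=g(I_{\le i},J_{\ge j}),\qquad E(i,j)=g(I_{\ge i},J_{\le j}),$$
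$$A(U)=g(U,J),\qquad B(V)=g(I,V),\qquad\gamma(U\times V)=g(U,V).$$
Condition (S1) follows from (1). For (S2), decompose a max flow from $I_{\le i'}$ to $J_{\ge j}$ into paths. Each path starts in $I_{\le i}$, or ends in $J_{\ge j'}$, or belongs to a cell of $[i,i']\times[j,j']$. The three groups are bounded by the three terms of (S2). The lists of all these strips have total length $O(k\log k)$.

**Lemma 8.** *The gadgets of a hole can route the endpoint pairs of any family of residual flow paths that start and end on that hole and jointly respect the residual capacities. For a critical $S$, every flow through these gadgets carries $O(\Lambda\log^3k)\cdot c_x(S)$ units on paths from $S\cap T$ to $T\setminus S$.*

*Proof.* Each ordered pair of distinct terminals of the hole is a cell of exactly one strip. By the definition of $g$, the traffic in each strip satisfies the conditions of Lemma 6(a). This proves the first claim.

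Let $Z$ be the interval in which $S$ meets the hole, and let $\mu=c_x(S)$. Only $O(\log k)$ strips have terminals both inside and outside $Z$. In each of them, $(I\cap Z)\times(J\setminus Z)$ is a union of at most four rectangles $U\times V$, and each has $\gamma\le\mu$.

If $J\cap Z=\emptyset$, then $A(U)\le\mu$. If $I\subseteq Z$, then $B(V)\le\mu$. In the remaining case, if there is any rectangle at all, $Z$ has one end gap inside $I$ and the other inside $J$. Then $I\cap Z$ and $J\cap Z$ are both prefixes, so that $D\le\mu$ on the rectangle, or both suffixes, so that $E\le\mu$. In all cases Lemma 6(c) applies. □

If $N$ has one hole, let $H$ be the union of these gadgets, sharing only the terminals. A max residual flow decomposes into paths, so Lemma 8 gives (H1). A flow in $H$ decomposes into paths that each cross one gadget, so Lemmas 7 and 8 give (H2). Given $x$, the values of $g$ are range minima over the entries from Lemma 2(a), corrected by prefix sums of $x$. Hence $H$ is built in $\tilde O(k)$ time.

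# 5 Pieces with Two Holes

Now let $N$ be drawn in an annulus, with holes $T_1$ and $T_2$ on two distinct faces. A vertex set $S$ is *transversal* if it meets both holes in proper intervals and its leaving arcs form two edge-disjoint simple dual paths: a path $P_1$ from a gap of $T_1$ to a gap of $T_2$, and a path $P_2$ in the other direction. A critical set that meets both holes in proper intervals is transversal.

Such paths may wind around the annulus many times. In [20], both ends of a path lie on the same boundary, and two copies of the cut-open graph distinguish the relevant cases. We show that a constant number of copies is enough here too, provided that we cut along the right path.

## 5.1 Cutting the Annulus Open

We regard a dual path as an antisymmetric function on arcs with values in $\{0,\pm1\}$. For an antisymmetric $\tau$, let $\|\tau\|=\sum_e c(e)\max(\tau(e),0)$. This quantity is subadditive, and for a path it is the length.

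Let $w$ be a simple dual path from a gap of $T_1$ to a gap of $T_2$. Cut the annulus along $w$ and glue infinitely many copies side by side. The resulting *cover* has vertices $(v,a)$ for $a\in\mathbb Z$, and an arc $e=(u,v)$ lifts to the arcs from $(u,a)$ to $(v,a+w(e))$. We think of $a$ as increasing from left to right. The copies of $T_1$ form the *lower* list of terminals, and the copies of $T_2$ form the *upper* list.

For an integer function $h$, let $L_h=\{(v,a):a\le h(v)\}$. Counting lifts of each arc gives
$$c(L_h)=\|w+\nabla h\|,\qquad c(\bar L_h)=\|-w-\nabla h\|.$$

The next proof uses a level-set argument of a kind that is standard in discrete convex analysis [23].

**Lemma 9.** *In $O^*(|N|)$ time we can choose $w$ so that the following holds. Let $S$ be a transversal set of least capacity among the sets with its trace. Then there are functions $h,h'$ with values in $[-1,4]$ such that:*

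- *$h-h'=\chi_S$ on $T$;*
- *each of $L_h$ and $L_{h'}$ meets the lower and the upper list in prefixes;*
- *$c(L_h)+c(\bar L_{h'})\le c(S)$.*

*Proof.* Start with any $w$, and let
$$\Psi(h,h')=\|w+\nabla h\|+\|-w-\nabla h'\|.$$
Call a pair $(h,h')$ *pinned* if, on each hole, both functions equal one common constant. Let $(h_*,h'_*)$ be a pinned pair that minimizes $\Psi$ and, subject to this, minimizes $\|w+\nabla h\|$.

We can find this pair by minimizing $K\Psi+\|w+\nabla h\|$ for an integer $K>\Psi(0,0)$. Take two copies of $N$, reverse the arcs of the second, and contract the two copies of each hole into one vertex. On this graph the objective has the form
$$\sum_{e=(u,v)}\kappa_e\max(0,\,b_e+\pi(u)-\pi(v)),\qquad b_e\in\{0,\pm1\},$$
where $\pi$ is an integer potential. This is the linear programming dual of a min-cost circulation problem with capacities $\kappa_e$ and costs $-b_e$, so it is solved in $O^*(|N|)$ time.

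The function $w+\nabla h_*$ is a unit dual flow between the ends of $w$. Suppose that it contains a directed cycle $\zeta$. Then $\zeta=\nabla\psi$ for a function $\psi$ that is constant on each hole. Subtract $\psi$ from both $h_*$ and $h'_*$. The first term of $\Psi$ decreases by $\|\zeta\|>0$, and the second increases by at most $\|\zeta\|$. This contradicts the choice of the pair. So $w+\nabla h_*$ is a simple path, and we take it as the new $w$. Subtracting $h_*$ from both functions, we may now assume that $h_*=0$ and that $h'_*$ vanishes on $T$.

Let $S$ be given, with paths $P_1$ and $P_2$. The lifts of $P_1$ are disjoint curves across the cover. So the vertices to the left of one lift form a set $L_{h_0}$, with $w+\nabla h_0=P_1$. Put $h_0'=h_0-\chi_S$. Since $P_1+P_2=\nabla\chi_S$, we have $-w-\nabla h_0'=P_2$, and $L_{h_0'}$ is the left side of a lift of $P_2$. Thus both sets meet the two lists in prefixes, and $\Psi(h_0,h_0')=c(S)$.

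Regard $\Delta=(h_0-h_*,\,h_0'-h'_*)$ as one function on two copies of the vertex set. For such functions write $\Phi(\Delta)=\Psi((h_*,h_*')+\Delta)$. Let $\chi_\ell$ be the indicator of $\{\Delta\ge\ell\}$.

On each hole, $h_0$ takes at most two consecutive values. So on the two copies of a hole, $\Delta$ takes values among three consecutive integers. It follows that, for all but at most four levels $\ell$, the function $\chi_\ell$ is constant on the two copies of each hole. Call these levels *free*. For a free level, the pair $(h_*,h_*')+\chi_\ell$ is pinned, and therefore $\Phi(\chi_\ell)\ge\Phi(0)$. Let $\hat\Delta$ be the sum of $\chi_\ell$ over the levels that are not free.

The function $\Phi$ is a sum of terms $\varphi(\Delta(u)-\Delta(v))$ with $\varphi$ convex. Consider one term, and suppose that $\Delta(u)-\Delta(v)=\delta\ge0$. Then $\hat\Delta(u)-\hat\Delta(v)=\hat\delta\in[0,\delta]$, and exactly $\delta-\hat\delta$ free levels separate $u$ from $v$. By convexity,
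$$\varphi(\delta)-\varphi(\hat\delta)\ge(\delta-\hat\delta)\,(\varphi(1)-\varphi(0)).$$
The case $\delta<0$ is symmetric. Summing over all terms gives
$$\Phi(\Delta)-\Phi(\hat\Delta)\ \ge\sum_{\ell\text{ free}}\big(\Phi(\chi_\ell)-\Phi(0)\big)\ \ge\ 0.$$

Put $(h,h')=(h_*,h_*')+\hat\Delta$. Then $\Psi(h,h')\le c(S)$, and $h$ has values in $[0,4]$. On each hole, $h-h_0$ and $h'-h_0'$ equal one common constant. This gives the first two properties.

It remains to bound $h'$. Let $\pi=h-h'$. By subadditivity,
$$\sum_\ell c(\{\pi\ge\ell\})=\|\nabla\pi\|\le\Psi(h,h')\le c(S).$$
The set $\{\pi\ge1\}$ has the same trace as $S$, so it alone contributes at least $c(S)$. All capacities are positive and $N$ is connected, so every other level set is empty or contains all vertices. Hence $\pi\in\{0,1\}$, and $h'$ has values in $[-1,4]$. □

Let $\tilde N$ be the cover with all copies $a\le-7$ contracted into a vertex $v_L$ and all copies $a\ge7$ contracted into a vertex $v_R$. It has size $O(|N|)$, and it is drawn in a disk. Its terminals, in cyclic order, are $v_L$, the lower list, $v_R$, and the upper list reversed. We preprocess $\tilde N$ by Lemma 2(a). A *left set* is a vertex set of $\tilde N$ that contains $v_L$, omits $v_R$, and meets both lists in prefixes.

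Given $x$, fix for the analysis a flow in $N$ with boundary vector $x$. Let $\sigma$ be its net amount across $w$. The lift of this flow to $\tilde N$ has boundary value $x(u)$ at each copy of $u$, value $\sigma$ at $v_L$, and value $-\sigma$ at $v_R$. We write $\tilde c$ and $\tilde g$ for residual capacities and max residual flow values in $\tilde N$.

The algorithm does not know $\sigma$. However, $\sigma$ enters $\tilde c(L)$ with sign $-1$ for every left set $L$, and enters $\tilde c(\bar L)$ with sign $+1$. We will only need sums of one value of each kind, so we can compute them by range minima with $\sigma$ replaced by zero.

**Lemma 10.** *Let $S$ be as in Lemma 9, and let $u\in S\cap T$. There are left sets $L$ and $L'$ with*
$$\tilde c(L)+\tilde c(\bar L')\le c_x(S)$$
*such that the terminals in $L\setminus L'$ are exactly one copy of each terminal in $S$, including $(u,0)$. Shifting $L$ or $L'$ by one copy in either direction gives a left set with the same residual capacities.*

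*Proof.* Subtract $h(u)$ from both functions of Lemma 9. Their values now lie in $[-5,4]$. So $L=L_h$, $L'=L_{h'}$ and their shifts are left sets. The boundary values of $L$ and $L'$ sum to amounts that differ by $x(S\cap T)$, which gives the inequality. The last claim holds because the residual cover is periodic. □

We will use one more observation. Take simple residual flow paths in $N$ that jointly respect the residual capacities, and lift each of them once, starting from any copy of its first vertex. The resulting walks in $\tilde N$ jointly respect the residual capacities of $\tilde N$, since each path uses an arc at most once.

## 5.2 Evaluating Cuts Within a Hole

Everything that follows is symmetric in the two holes, and we describe it for $T_1$. For a proper interval $Z\subset T_1$, consider the sets $S$ with $S\cap T_1=Z$. Let $F^0(Z)$ be their least capacity subject to $S\cap T_2=\emptyset$, and let $F^1(Z)$ be their least capacity subject to $T_2\subseteq S$. Let $d(Z)$ be the least value of $c_x(S)$ with no condition on $T_2$.

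**Lemma 11.** *After $O^*(|N|)$ preprocessing, $F^0$ and $F^1$ can be evaluated in $\tilde O(1)$ time. Given $x$, after $\tilde O(k)$ further time, $g(U,V)$ can be evaluated in $\tilde O(1)$ time for any disjoint intervals $U,V\subset T_1$.*

*Proof.* Push a max flow from $T_1$ to $T_2$. It saturates a set $S_0$ with trace $T_1$. By submodularity, replacing a set $S$ with $S\cap S_0$ does not increase its residual capacity. So in this residual network the condition $S\cap T_2=\emptyset$ can be dropped. Hence $F^0(Z)$ is the outflow from $Z$ plus the value that Lemma 2(a) gives for the residual network with terminal set $T_1$. For $F^1$, push a max flow from $T_2$ to $T_1$ and take unions with the saturated set instead.

Now let $x$ be given. By Lemma 2(b), applied to the residual network with terminal set $T_1$, the value $g(U,V)$ is a range minimum over $d$. So it suffices to evaluate $d$.

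Let $u$ be the last terminal of $Z$, and let $\tilde Z$ be the lift of $Z$ that is contiguous in the lower list and ends at $(u,0)$. Let $\tau(Z)$ be the minimum of $\tilde c(L)+\tilde c(\bar L')$ over left sets $L$ whose lower prefix ends with $\tilde Z$ and left sets $L'$ whose lower prefix ends just before $\tilde Z$. This is a sum of two range minima in $\tilde N$. We claim that
$$d(Z)=\min\{F^0(Z)-x(Z),\ \ F^1(Z)-x(Z)-x(T_2),\ \ \tau(Z)\}.$$

The first two terms are clearly at least $d(Z)$. For the third, take a max residual flow from $Z$ to $T_1\setminus Z$, and lift its paths so that they start in $\tilde Z$. Each lift starts in $L\setminus L'$ and ends outside it, so it leaves $L$ or enters $L'$. Hence $d(Z)\le\tau(Z)$.

Conversely, by Lemma 2(a), $d(Z)$ is attained by a set $S$ bounded by a simple path in the dual in which the gaps of $T_2$ are merged. If $S$ avoids or contains $T_2$, one of the first two terms equals $d(Z)$. Otherwise the path passes through the second hole once, and $S$ is transversal. It has the least capacity among sets with its trace, so Lemma 10 gives $\tau(Z)\le c_x(S)$. □

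By Lemma 11, we can build the gadgets of Section 4.3 for both holes in $\tilde O(k)$ time.

## 5.3 Flow Between the Holes

We add one strip for the flow from $T_1$ to $T_2$, and a symmetric one for the opposite direction. Let $I$ be the lower terminals of copy $0$. Let $J$ be the whole upper list of $\tilde N$, which has $13$ copies of $T_2$. In the gadget, each entry of $J$ leads to the terminal that it copies.

Let $I^{\leftarrow}_i$ consist of $v_L$ and all lower terminals up to and including the $i$-th entry of $I$. Let $I^{\rightarrow}_i$ consist of $v_R$ and all lower terminals from that entry on. With $p=|I|$, define
$$\delta_R=\tilde g(I_p^{\leftarrow},\{v_R\}),\qquad\delta_L=\tilde g(I_1^{\rightarrow},\{v_L\}),$$
$$D(i,j)=\tilde g(I_i^{\leftarrow},\,J_{\ge j}\cup\{v_R\})+\delta_L,\qquad E(i,j)=\tilde g(I_i^{\rightarrow},\,J_{\le j}\cup\{v_L\})+\delta_R.$$
All arguments of $\tilde g$ are intervals of $\tilde N$, and $\sigma$ cancels in $D$, in $E$ and in $\delta_L+\delta_R$. By Lemma 2(b), these three quantities can be evaluated in $\tilde O(1)$ time.

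When we apply $g$ or a trace condition in $N$ to an interval of $I$ or $J$, we mean its projection to $N$. We define the remaining functions as follows.

- $\gamma(U\times V)=13\,g(U,V)$. This function is used only in the analysis.
- $A(U)$ is the least $c_x(S)$ such that $S$ avoids $T_2$ and meets $T_1$ in an interval containing $U$.
- $B(V)$ is the least $c_x(S)$ such that $S$ contains $T_1$ and meets $T_2$ in an interval avoiding $V$.

The value $A(U)$ is given by a range minimum over $F^0-x$, together with the single trace $T_1$, whose min cut value is precomputed. The value $B(V)$ is obtained in the same way from the function $F^1$ of the hole $T_2$.

Condition (S1) follows from (1) in $\tilde N$. For (S2), decompose a max flow from $I_{i'}^{\leftarrow}$ to $J_{\ge j}\cup\{v_R\}$ into paths that meet these two sets only at their ends. The paths that start in $I_i^{\leftarrow}$ carry at most $D(i,j)-\delta_L$. Those that end in $J_{\ge j'}\cup\{v_R\}$ carry at most $D(i',j')-\delta_L$. The remaining paths belong to cells of $[i,i']\times[j,j']$ and avoid $v_L$ and $v_R$. They project to $N$ with congestion at most $13$, so they carry at most $\gamma$ of that rectangle. The argument for $E$ is symmetric.

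Finally, we add one *extra hub* to the gadget. Its capacity is $\delta_L+\delta_R$, and its rectangle is the product of $I$ with the entries of $J$ in copy $0$.

**Lemma 12.** *This gadget can route the endpoint pairs of any family of simple residual flow paths from $T_1$ to $T_2$ that jointly respect the residual capacities. For a critical $S$, every flow through the gadget carries $O(\Lambda\log^2k)\cdot c_x(S)$ units on paths from $S\cap T_1$ to $T_2\setminus S$.*

*Proof.* Lift the paths so that they start in $I$. Those that end in $J$ form an admissible traffic, which we route through the ordinary hubs. The others end in $v_L$ or $v_R$ and carry at most $\delta_L+\delta_R$ units. We route them through the extra hub. The gate of $U$ carries only flow that goes from $U$ to $T_2$ in $N$, which is at most $A(U)$. The same holds for the gates of $J$. This proves the first claim.

Let $\mu=c_x(S)$. The cells that lead from $S$ to $\bar S$ form $O(1)$ rectangles $U\times V$, each with $\gamma\le13\mu$. If $S\cap T_2=\emptyset$, then $A(U)\le\mu$. If $T_1\subseteq S$, then $B(V)\le\mu$. In both cases Lemma 6(c) bounds the flow through the ordinary hubs, and Lemma 6(b) bounds the flow through the extra hub.

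In the remaining case, if there is any such cell, $S$ is transversal. Let $(i,j)$ be one of the cells, let $(u,0)$ be the $i$-th entry of $I$, and take $L$ and $L'$ from Lemma 10. The right shift of $L$ contains $I_p^{\leftarrow}$, so $\delta_R\le\tilde c(L)$. The left shift of $L'$ avoids $I_1^{\rightarrow}$, so $\delta_L\le\tilde c(\bar L')$. Thus the extra hub has capacity at most $\mu$.

The $j$-th entry of $J$ is not in $L\setminus L'$. If it is outside $L$, then $L$ separates $I_i^{\leftarrow}$ from $J_{\ge j}\cup\{v_R\}$, and
$$D(i,j)\le\tilde c(L)+\delta_L\le\mu.$$
If it is in $L'$, then $\bar L'$ separates $I_i^{\rightarrow}$ from $J_{\le j}\cup\{v_L\}$, and
$$E(i,j)\le\tilde c(\bar L')+\delta_R\le\mu.$$
So Lemma 6(c) applies again. □

Let $H$ be the union of the gadgets of the two holes and the two gadgets between the holes. Lemmas 8 and 12 give (H1), and together with Lemma 7 they give (H2). With Section 4.3, this establishes the statement assumed in Section 3.

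**Theorem 1.** *Let $N$ be a connected plane network with $m=O(n)$ edges and positive integer capacities bounded by $(nC)^{O(1)}$, whose $k$ terminals are leaves lying on at most two faces. After $O^*(m)$ preprocessing, given any feasible integer vector $x$, we can build in $\tilde O(k)$ time an $O(\log^3k\cdot\log nC)$-sparsifier of $(N,x)$ with $\tilde O(k)$ arcs.*

We now collect the running times. Starting a phase takes $O^*(n)$ time, and each update within it takes $O^*(r)$ time. The cost of starting a phase is made worst-case by standard global rebuilding. We build the next structure in the background from a snapshot, over $\lceil n/r\rceil$ updates. It then catches up by performing two pending updates for each new one. Every structure sees $O(n/r)$ updates, so the bounds of Section 3.1 still hold. Together with Lemma 4, this gives our main result.

**Theorem 2.** *Let $G$ be an $n$-vertex planar digraph with integer capacities, supplies and demands in $[0,C]$, subject to updates that keep it planar. For every $r\in[1,n]$, there is a deterministic data structure with $O^*(n)$ preprocessing time and $O^*(r)$ worst-case update time that reports the exact max flow value in $O^*(n/\sqrt r)$ time. For $r=n^{2/3}$, every operation takes $n^{2/3+o(1)}\log^{O(1)}C$ worst-case time.*

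To answer a query for a pair of vertices $(u,v)$, keep all supplies and demands at zero. Set $a(u)=b(v)=nC$, query, and undo the two updates.

**Corollary 1.** *A planar digraph with integer capacities in $[0,C]$ can be maintained deterministically under planarity-preserving arc insertions, arc deletions and capacity changes, with exact max flow queries between arbitrary pairs of vertices, in $n^{2/3+o(1)}\log^{O(1)}C$ worst-case time per operation.*

# 6 Concluding Remarks

We showed that the exact max flow value of a planar digraph with any number of sources and sinks can be maintained in $n^{2/3+o(1)}\log^{O(1)}C$ time per operation. The flow inside the pieces is never computed during a query. Its boundary vector is enough to build a sparse approximation of the residual network, and a polylogarithmic number of such approximations gives the exact value.

Several questions remain. Our bound needs integer capacities, and it inherits an $n^{o(1)}$ factor from the general flow algorithm. Can one get $\tilde O(n^{2/3})$ time for real capacities, as is known for a single pair in undirected graphs [11]? Can the exponent be lowered towards $1/2$? Finally, does a similar approach give sublinear update time for min-cost flow, or for digraphs that exclude a fixed minor?
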